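# Asymptotic freedom and a stationary continuum limit for stochastic reaction–diffusion equations in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Noise makes the parameters of a reaction–diffusion equation depend on scale. For additive white noise this dependence has been studied below four space dimensions, first at one loop and later non-perturbatively. In $d=4$ the closest existing construction has an unstable reaction term and is local in time. We show that a cubic many-component system without detailed balance can be both dissipative and asymptotically free. We renormalize it non-perturbatively and bound its solutions uniformly in the cut-off and in the initial and boundary data. Along subsequences of cut-offs we obtain stationary, non-Gaussian continuum limits on all of $\mathbb R\times\mathbb R^4$. The coupling runs asymptotically as the one-loop beta function predicts. The field, the diffusion constant and the noise amplitude need no counterterms.

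*Keywords:* Reaction–diffusion; Renormalization group; Asymptotic freedom

## I. Introduction

Reaction–diffusion (RD) equations with additive noise are standard models of pattern formation and critical dynamics. When the noise is white, a short distance cut-off is needed in $d\ge2$. One then asks whether the parameters can be adjusted so that a non-linear theory survives its removal, and whether that theory has a steady state.

Hochberg, Molina-París and Visser [1] examined the first question at one loop. They found the polynomial RD equation to be finite in $d=0,1$ and renormalizable in $d=2,3$, with no wavefunction renormalization and with running couplings only in $d=2$. They regarded $d\ge4$ as non-renormalizable. Non-perturbative constructions followed for polynomial kinetics in $d=2$ [2] and cubic kinetics in $d=3$ [3,4]. Global bounds for the cubic equation are now known up to, but excluding, the critical dimension four [5–7].

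In $d=4$ the gradient equation faces a dilemma. The stable sign of the coupling is not asymptotically free [8], and for one component the equilibrium continuum limits are Gaussian [9]. The unstable sign is asymptotically free. For that sign Ferdinand [10] recently constructed solutions of the $O(N)$ equation at large $N$. They live on a torus, start from a prescribed initial condition, and exist up to a small random time. Neither global solutions nor a steady state are expected for that equation [10].

In this paper we show that the dilemma can be avoided away from equilibrium. Our example has two $N_1\times N_2$ matrices of concentrations, with $\tau=N_1/N_2$ small and fixed and $N_1$ large. Writing $D=\partial_t-\nabla^2$, its leading terms are

$$
\begin{aligned}
Du&=g\,\big(uv^Tv-8\tau\,uu^Tu+N_2^{-1}\,\mathrm{tr}(vv^T)\,u+\cdots\big)+r_1u+\sqrt{3/4}\;\xi_1,\\
Dv&=g\,\big(-vu^Tu-6\tau\,vv^Tv-N_2^{-1}\,\mathrm{tr}(uu^T)\,v+\cdots\big)+r_2v+\xi_2 .
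\end{aligned}
$$

Here $g\sim128\pi^2/(N_2\log\mu)$ at wavenumber cut-off $\mu$. The first terms exchange the two species and conserve the size of the field. Because the noise amplitudes differ, fluctuations strengthen this exchange at long distances, which gives asymptotic freedom. The second terms damp large fields.

We prove that this system has stationary non-Gaussian continuum limits in infinite volume. To our knowledge, no such result was available for a polynomial RD system with additive white noise in $d=4$.

Several ingredients come from earlier work. Couplings of opposite sign between two species were studied in the $\varepsilon$-expansion by Young, Gorshkov, Foss-Feig and Maghrebi [11]. A different route to stable asymptotic freedom, with an imaginary coupling at large $N$, appears in [12]. The effective reaction term is Kupiainen's [4], and its localization by Taylor expansion follows Duch [13]. The use of many components against large fluctuations, and the marginal irrelevance of the wavefunction and noise parameters, are in [10]. The maximum principle for a coarse-grained equation is due to Moinat and Weber [6], and flow equations were combined with coercive estimates in [14].

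What is new is the dissipative asymptotically free trajectory, a renormalization group argument that needs no Feynman graph expansion, and the a priori bound at criticality. Section II states the results and Sections III–VI prove them. The example and an averaging inequality are treated in the appendices.

## II. Reaction–diffusion systems in four space dimensions

We write $z=(t,\vec x)\in\mathbb R^5$, $|z|=|t|^{1/2}+|\vec x|$ and $\Lambda z=(\Lambda^2t,\Lambda\vec x)$. Balls $B(z,\ell)$ refer to this distance, and $G$ is the heat kernel.

The field takes values in a real normed space $X$ of finite dimension $N$. The white noise $\xi$ has covariance $\Sigma=\sum_i s_i\otimes s_i$, with $s_i\in X$. We normalize it so that
$$\sum_i e(s_i)^2\le|e|^2\qquad(e\in X^*).\tag{1}$$
The stationary free field is $\Psi=G*\xi$.

A cubic map $g(x)=g[x,x,x]$ on $X$ is given the norm of its symmetric trilinear form. We call it *$c$-dissipative* if for each $x\neq0$ there is $e\in X^*$ with
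$$|e|=1,\qquad e(x)=|x|,\qquad e(g(x))\le-c|x|^3 .$$
The one-loop renormalization group equation will be $\mu\,dg/d\mu=-\mathcal B(g)$, where
$$\mathcal B(g)(x)=\frac{9}{16\pi^2}\sum_i g\big[s_i,x,g[s_i,x,x]\big].\tag{2}$$

Set $L=16$. Let $\varrho$ be a smooth probability density supported in $B(0,1)$ and invariant under $\vec x\to-\vec x$. The equation with cut-off $L^M$ is
$$D\phi=g_M(\phi)+L^{2M}r_M\phi+\big(L^{6M}\varrho(L^M\cdot)\big)*\xi ,\tag{3}$$
with $g_M$ cubic and $r_M$ linear. A solution is *non-anticipating* if its values before time $t$ are independent of the noise after time $t+L^{-2M}$.

To separate scales, cut $G$ off smoothly inside $B(0,1)$. Add a smooth function supported there so that all moments of parabolic degree at most two vanish, keeping the reflection symmetry. Call the result $H$. Then $DH=\delta_0-\theta$, where $\theta$ is smooth, has integral one, and has vanishing moments of degrees one and two. Define
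$$\mathcal S\varphi(z)=L^{-1}\varphi(z/L),\qquad \mathcal Pf(z)=L^3(\theta*f)(Lz).$$
For $\Lambda=L^j$ we have
$$\mathcal P^jf(z)=\Lambda^3\int\Theta^j(z-y)f(\Lambda y)\,dy,\qquad \widehat{\Theta^j}(\omega)=\prod_{i=1}^j\hat\theta(L^{-i}\omega).\tag{4}$$
The first factor in the product decays rapidly. The others are bounded and equal $1+O(|L^{-i}\omega|)$, so their product grows at most polynomially. Hence for $j\ge1$ the kernels $\Theta^j$ are smooth, supported in $B(0,1/15)$, and equal to $\Theta^\infty+O(L^{-j})$ in every $C^s$ norm.

Put $\Theta_n=\Theta^{M-n}$, or $\Theta_n=\Theta^\infty$ once the cut-off is removed. The block fields are $\phi_n=\Theta_n*[L^{-n}\phi(L^{-n}\cdot)]$. With $f_n=D\phi_n$ they obey
$$\phi_n=\mathcal S\phi_{n-1}+H*f_n,\qquad f_{n-1}=\mathcal Pf_n .\tag{5}$$
We define $\Psi_n$ in the same way, using the mollified noise when $M<\infty$, and set $\xi_n=D\Psi_n$.

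**Theorem 1.** *For each $c>0$ there is $b_0(c)$, independent of $X$, with the following property. Assume (1), and let $Q$ be a $c$-dissipative cubic map with*
$$|Q|\le1,\qquad \mathcal B(Q)=bQ,\qquad b\ge b_0(c).$$
*Put $\lambda_n=1/(b\,n\log L)$. There are $n_0,C,\sigma>0$ and bare parameters $g_M=\lambda_M(Q+O(M^{-\sigma}))$ and $r_M=o(1)$ such that:*

*(a) Every classical solution of (3) on $B(0,1)$, whatever its initial and boundary data, satisfies*
$$\mathbb E\sup_{|z|\le L^n/4}|\phi_n(z)|^{50}\le Cn^{25}\qquad(n_0\le n\le M).$$

*(b) Equation (3) has non-anticipating solutions on $\mathbb R^5$ that are stationary in space and time jointly with $\xi$. They are tight as distributions when $M\to\infty$.*

*(c) Every limit point $(\phi,\xi)$ of these solutions satisfies $\mathbb E|\phi_n(0)-\Psi_n(0)|^8\le Cn^{-\sigma}$.*

*(d) No limit point is Gaussian. More precisely, there are $y\in\mathbb R^5$ and $I_0>0$ such that, for $e\in X^*$ and $Y_n=e(\phi_n(y))$, the connected four-point function obeys*
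$$\langle D\phi_n(0);Y_n;Y_n;Y_n\rangle_c=6\lambda_n\big(I_0\,Q(\Sigma e)+o(1)\big)\qquad(n\to\infty).\tag{6}$$

The leading term in (6) is non-zero whenever $\Sigma e\ne0$, because $Q$ is dissipative.

**Theorem 2.** *There is $c>0$ for which the hypotheses of Theorem 1 can be met with arbitrarily large $b$.*

Theorem 2 is proved in Appendix A. It is essential that $b_0$ not depend on $N$. In Sections III, IV and VI B, constants $C$ in deterministic and probabilistic estimates are therefore independent of $X$, $b$, $n$, $M$ and the parameter $\delta$ below, unless stated otherwise.

We first choose small absolute exponents $\kappa\ll\sigma\ll\eta$. We then choose $\delta>0$ small depending on these and on $c$, and set $b_0=100\,\delta^{-7}$. Last, we choose $n_0$ large depending on all of the above and on $X$ and $Q$. All scales satisfy $n\ge n_0$.

## III. Computing the effective reaction term

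We seek a random functional $F_n$ with $f_n\approx F_n(\phi_n)$. It will be controlled for fields of size up to $R=R_n$, where
$$\lambda_nR_n^2=\delta .$$
Thus $R_n^2$ is proportional to $n$.

For a field $v$ with values in the complexification of $X$, let $|v|_z$ be its $C^8$ norm on $B(z,1)$. Put
$$\|v\|=\sup_z|v|_z,\qquad [v]_z=\sup_y e^{-|y-z|/2}|v|_y .$$
The functionals $F_n$ are holomorphic on $\|\varphi\|<R_n$.

Start with $F_M(\varphi)=g_M(\varphi)+r_M\varphi+\xi_M$. Given $F_n$ and $g_n$, set $W_n=F_n-\Theta_n*g_n$. We truncate $W_n$ where the noise makes it too large:
$$
\omega_n(z)=R^{-1}\sup_{\|\varphi\|<R}\ \sup_{|y-z|\le2}|W_n(\varphi)|_y,\qquad
\chi_n=\varrho*\min(1,\delta/\omega_n),
$$
$$\hat F_n=\Theta_n*\hat g_n+\chi_nW_n .$$
Here $\hat g_n$ is the radial retraction of $g_n$ to the ball of radius $2\lambda_n$. These truncations belong to the proof only, and equation (3) is not modified.

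For $\|\varphi\|<R/4$, let $\Phi_n(\varphi)$ solve $\Phi=\varphi+H*\hat F_n(\Phi)$. Define
$$\mathcal N_n(\varphi)=\hat F_n(\Phi_n(\varphi))-\hat F_n(\varphi),\qquad F_{n-1}=\mathcal L(F_n+\mathcal N_n),$$
where $\mathcal LF=\mathcal P\circ F\circ\mathcal S$. Equivalently,
$$F_{n-1}(\varphi)=\mathcal P\big[\hat F_n(\Phi_n(\mathcal S\varphi))+(F_n-\hat F_n)(\mathcal S\varphi)\big].\tag{7}$$
Where the truncation is inactive, this is the recursion dictated by (5).

The running parameters are read off on constant fields $x$:
$$\mu_nx=\mathbb E\,\mathcal N_n'(0)[x],\qquad 6\beta_n(x)=\mathbb E\,\mathcal N_n'''(0)[x,x,x],$$
$$r_{n-1}=L^2(r_n+\mu_n),\qquad g_{n-1}=g_n+\beta_n .\tag{8}$$
Let $\mathcal N_n^\perp(\varphi)=\mathcal N_n(\varphi)-\Theta_n*(\mu_n\varphi+\beta_n(\varphi))$. Then
$$W_n(\varphi)=\xi_n+\Theta_n*r_n\varphi+\sum_{n<k\le M}\mathcal L^{k-n}\mathcal N_k^\perp(\varphi),\tag{9}$$
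and $6g_n(x)=\mathbb EF_n'''(0)[x,x,x]$. The construction commutes with translations and with $\vec x\to-\vec x$, and it is odd under $(\varphi,\xi)\to(-\varphi,-\xi)$.

**Lemma 3.** *The construction is defined for all bare parameters, and $\mu_n,\beta_n$ depend continuously on them. Let $\operatorname{osc}_{z,\ell}$ denote the largest change, measured in $|\cdot|_z$, caused by altering the field and the white noise outside $B(z,\ell)$, in the units of scale $n$. Then*
$$|\hat F_n|_z\le C\delta R,\qquad \operatorname{osc}_{z,\ell}\hat F_n\le C\delta Re^{-\ell},\tag{10}$$
$$|\mathcal N_n|_z\le C\delta^2R,\qquad \operatorname{osc}_{z,\ell}\mathcal N_n\le C\delta^{3/2}Re^{-\ell/4}.\tag{11}$$
*On the ball of radius $R/2$,*
$$[\hat F_n(\varphi)-\hat F_n(\tilde\varphi)]_z\le C\delta\,[\varphi-\tilde\varphi]_z .\tag{12}$$

*Proof.* Assume (11) for $k>n$, and write $\Lambda=L^{k-n}$. For $\ell\ge3$ the local terms in (9) do not change, so
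$$\operatorname{osc}_{z,\ell}W_n\le C\delta^{3/2}\sum_{k>n}\Lambda^3R_ke^{-\Lambda(\ell-2)/4}\le\delta Re^{-\ell}.$$
The last step holds for small $\delta$, and it removes any dependence on the previous constants.

The definition of $\chi_n$ gives $|\chi_nW_n|_z\le C\delta R$. Moreover,
$$|\min(1,\delta/\omega)-\min(1,\delta/\tilde\omega)|\le\frac{|\omega-\tilde\omega|}{\max(\omega,\tilde\omega)}.$$
These facts give (10).

To obtain (12), split a variation $v$ smoothly into shells $v_j$ at distance about $j$ from $z$. Cauchy's estimate and (10) give $|\hat F_n'(\varphi)v_j|_z\le C\delta e^{-j}\|v_j\|$, which we sum over $j$.

The equation for $\Phi_n$ is therefore a contraction, with $\|\Phi_n(\varphi)-\varphi\|\le C\delta R$. This gives the first bound in (11). If the data change outside $B(z,\ell)$, then (10) and (12) show that $\Phi_n$ changes by at most $CRe^{-\ell/2}$ in $[\cdot]_z$. So $\mathcal N_n$ changes by at most $C\delta Re^{-\ell/2}$. The geometric mean of this and the first bound completes (11).

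Finally, every step is Lipschitz in the uniform norm, which gives continuity in the parameters. ∎

## IV. Estimation of the Taylor coefficients

For a random $m$-linear map $T$ on fields, let $|T|_z$ be the supremum of $|T[v_1,\dots,v_m]|_z$ over $\|v_i\|\le1$. When $m=0$, $T$ is a field. We write $\|T\|_p$ for the $L^p$ norm of $|T|_0$, and set
$$\epsilon=\sqrt p/R .$$

Call $T$ *tame* if it is stationary, $|T|_z\le C$, and $|T[v_1,\dots,v_m]|_z\le Ce^{-\ell/C}$ whenever $\|v_i\|\le1$ and one $v_i$ vanishes on $B(z,\ell)$. A tame map extends to arguments of polynomial growth. By Lemma 3 and Cauchy's estimate, $R^{m-1}\hat F_n^{(m)}$, $R^{m-1}\mathcal N_n^{(m)}$ and $(1-H*\hat F_n')^{-1}$ are tame at the base points used below.

We say that a tame $T$ has *order $a$* if $\|T\|_p\le C\epsilon^a$ for all $p\ge1$. Orders add under composition, up to an arbitrarily small loss. Indeed,
$$|T[S_1,\dots,S_m]|_0\le C|T|_0\prod_i\sup_{|y|\le\ell}|S_i|_y+Ce^{-\ell/C}.\tag{13}$$
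Each supremum costs a factor $C\ell^6$ in $L^p$. We apply Hölder's inequality and take $\ell=C\log(2/\epsilon)$.

For typical sizes we use a coarser notation. We write $T\prec A$, or $T=O_\prec(A)$, if $\|T\|_p\le C_pR^{C\kappa}A$ for every fixed $p$. The constant in the exponent is absolute, while $C_p$ may depend on $X$, $b$ and $\delta$. A term is *negligible* if its moments decay faster than every power of $R$. By (13), such sizes multiply under composition.

Call scale $n$ *admissible* if
$$|g_n/\lambda_n-Q|\le n^{-\sigma},\qquad |r_n|\le R_n^{-2+5\kappa}.\tag{14}$$
In that case $\hat g_n=g_n$. Put $T_m=\chi_nW_n^{(m)}(0)$, and let $w_n=F_n(0)-\xi_n$ be the noise generated by the reaction. Using any fixed inner product on $X$, define
$$\langle\!\langle Y,Y'\rangle\!\rangle=\int\mathbb E\,Y(0)\cdot Y'(z)\,dz,\qquad \mathcal A_n=\langle\!\langle w_n,w_n\rangle\!\rangle .$$

**Proposition 4.** *If the scales $n,\dots,M$ are admissible, the following hold at scale $n$.*

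*(i) For all $p\ge1$ and $0\le m\le4$, $\|R^{m-1}T_m\|_p\le\epsilon^{a_m}$, where*
$$(a_0,\dots,a_4)=(1-\kappa,\ 3/2,\ 1-2\kappa,\ 7/5,\ 1-3\kappa).$$

*(ii) $W_n'(0)=\Theta_n*(r_n+Z_n)+O_\prec(R^{-2})$. Here $Z_n$ is a deterministic differential operator with constant coefficients, homogeneous of parabolic degree two, and $Z_n\prec R^{-2}$.*

*(iii) $\mathcal A_n\le R^{-3\eta}$ and $w_n\prec R^{-\eta}$. The value $w_n(0)$ has $L^2$ norm at most $R^{-\eta}$, and $L^p$ norm at most $R^2$ for $p\le R^2$.*

*(iv) $\mathbb P\big(\sup_{B(0,1)}\omega_n>C\delta^2\big)\le CL^{-100n}$. In particular, $F_n-\hat F_n$ is negligible.*

*Proof.* We use downward induction on $n$. The bounds on the marginal quantities $Z_n$ and $\mathcal A_n$ are derived in Section V from the statements at scales $k>n$. Everything else is proved here.

*Step 1: the increments.* Work at a scale $k>n$. Let $t_m=R^{m-1}T_m$, $\zeta=\Phi_k(0)/R$ and $V_m=R^{m-1}\hat F_k^{(m)}(\Phi_k(0))$. Let $V_m^0$ be the same derivative at zero.

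By (12), $[\zeta]_z\le C[t_0]_z$, so $\zeta$ has order $1-\kappa$. By the chain rule, $R^{m-1}\mathcal N_k^{(m)}(0)$ equals $V_m-V_m^0$ plus finitely many tame compositions containing at least two factors $V_j$. Taylor's formula and (13) give the following table.

| $m$ | $V_m-V_m^0$ | each other term contains | any order below |
|---|---|---|---|
| 0 | $t_1\zeta+\frac12t_2\zeta^2+O(\zeta^3)$ | (no other terms) | $5/2-\kappa$ |
| 1 | $t_2\zeta+O(\zeta^2)$ | two factors $V_1$ | $2-3\kappa$ |
| 2 | $O(\zeta)$ | a factor $V_1$ | $1-\kappa$ |
| 3 | $t_4\zeta+O(\zeta^2)$ | a $V_1$, or two factors $V_2$ | $3/2$ |
| 4 | $O(\zeta)$ | a $V_1$ or a $V_2$ | $1-2\kappa$ |

The same orders hold for $\mathcal N_k^\perp$. Each entry in the last column exceeds $a_m$ by at least $\kappa$.

*Step 2: the coefficients with $m\ge1$.* Let $p\le R_n^2$, $q=p+N$ and $\Lambda=L^{k-n}$. From now on $\epsilon$ refers to scale $n$. For $n_0$ large we have $\sqrt q/R_n\le2\epsilon^{1-\kappa^2}$. This is how the dependence on $N$ is absorbed.

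Let $T=R_k^{m-1}(\mathcal N_k^\perp)^{(m)}(0)$ have order $a$. Its contribution to $R_n^{m-1}W_n^{(m)}(0)$ is
$$\Big(\frac{R_n}{R_k}\Big)^{m-1}\Lambda^{3-m}\int\Theta^{k-n}(z-y)\,T[v_1(\cdot/\Lambda),\dots,v_m(\cdot/\Lambda)](\Lambda y)\,dy .\tag{15}$$
For $m=4$, Minkowski's inequality bounds this by $C\Lambda^{-1}\epsilon^a$.

For $m\le3$, expand each $v_i(\cdot/\Lambda)$ about $\Lambda y$ to second order in the five coordinates. At distance $\ell$, the remainder and its derivatives are $O(\Lambda^{-3}(1+\ell)^6)$. It therefore contributes at most $C\Lambda^{-1}\epsilon^{a'}$, for any $a'<a$.

The other terms in the integrand have the form
$$\Lambda^{-[\alpha]}\,T_\alpha(\Lambda y)[\partial^{\alpha_1}v_1(y),\dots,\partial^{\alpha_m}v_m(y)].$$
Here $[\alpha]$ is the total parabolic degree, and $T_\alpha(z)$ is the tensor obtained by applying $T$ to monomials centred at $z$. It has order $a'$ and depends locally on the noise, by (11).

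Consider first $T_\alpha-\mathbb ET_\alpha$. After a smooth cut-off, expand each $\partial^{\alpha_i}v_i$ and each derivative of $\Theta^{k-n}(z-\cdot)$ in Fourier series. These functions are bounded in $C^6(\mathbb R^5)$, so their coefficients have a fixed summable majorant. We apply Lemma 6 of Appendix B to each Fourier mode. Since $a'>0.9$, the result is at most
$$C\log^6(2\Lambda/\epsilon)\,\Lambda^{3-m-2.7}(\sqrt q/R_n)^{a'},$$
which is summable in $k$.

Now consider $\mathbb ET_\alpha$. If $m+[\alpha]\ge4$, it contributes at most $C\Lambda^{-1}\epsilon^{a'}$. The remaining cases are these:

- For $m=2$ the mean vanishes by oddness.
- For $m=1$, $[\alpha]=1$ it vanishes by reflection.
- For $m=1,3$ and $\alpha=0$ it was subtracted in $\mathcal N_k^\perp$.
- For $m=1$, $[\alpha]=2$ it survives. We replace $\Theta^{k-n}$ by $\Theta_n$, at relative cost $O(\Lambda^{-1})$, and define $Z_n$ as the sum over $k$ of the resulting operators.

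This proves the decomposition in (ii). With (14) and $Z_n\prec R^{-2}$, it also gives
$$\|R^{m-1}W_n^{(m)}(0)\|_p\le C\epsilon^{a_m+\kappa/2}\qquad(\epsilon\le1)\tag{16}$$
for $1\le m\le4$.

*Step 3: the coefficient with $m=0$.* Put $\Delta_k=\mathcal N_k(0)$, which is centred. Let $k_1=\min(M,n+\lceil10\log_LR_n\rceil)$. Then
$$w_n=\sum_{n<k\le k_1}\mathcal P^{k-n}\Delta_k+\mathcal P^{k_1-n}w_{k_1}.\tag{17}$$
Apply Lemma 6 to $\Delta_k/R_k$ with $a=3/2$, and write $\bar\epsilon=\sqrt q/R_n$. The $k$-th term is at most
$$CR_n\log^6(2\Lambda/\epsilon)\,\big(\bar\epsilon^{3/2}\Lambda^{-3/2}+\bar\epsilon R_n^{-1/2}\big).$$
The sum in (17) is therefore at most $CR_n\bar\epsilon^{7/5}$.

The last term vanishes if $k_1=M$. Otherwise $\Lambda=L^{k_1-n}\ge R^{10}$. Up to a uniformly negligible error, $w_{k_1}$ has range of dependence $\ell=\log^2R$. The term is then $\Lambda^3$ times a bounded number of averages, each of about $(\Lambda/\ell)^6$ independent centred variables. We use Rosenthal's inequality [15],
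$$\Big\|\sum Y_i\Big\|_{L^p}\le C\sqrt p\Big(\sum\|Y_i\|_{L^2}^2\Big)^{1/2}+Cp\Big(\sum\|Y_i\|_{L^p}^p\Big)^{1/p}.$$
With (iii) at scale $k_1$, and for $4\le p\le R^2$, it bounds the term by
$$C_X\big(\sqrt p\,\ell^3R^{-\eta}+p\,\ell^5\Lambda^{-3/2}R^2\big).$$

The Gaussian part obeys $\|\xi_n\|_p\le C\sqrt q$, by (1) and the net argument of Appendix B. We obtain (16) for $m=0$, the bound $w_n\prec R^{-\eta}$, and the $L^p$ bound in (iii).

By (4), the last term in (17) has mean square $\mathcal A_{k_1}\int|\Theta^{k_1-n}|^2+O(R^{-9})$ at the origin. So the $L^2$ norm of $w_n(0)$ is at most $C_X(R^{-2/5}+R^{-3\eta/2})\le R^{-\eta}$.

*Step 4: closing the induction.* We have
$$R^{m-1}|T_m|_z\le C\min\big(\delta,R^{m-1}|W_n^{(m)}(0)|_z\big).$$
For $\epsilon$ below a constant $\epsilon_0$ independent of $\delta$, (16) gives (i). For $\epsilon\ge\epsilon_0$, (i) follows on taking $C\delta\le\epsilon_0^2$.

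By (9), (11) and Cauchy's estimate, the Taylor remainder of $W_n$ beyond degree three is at most $C\delta^2R\sum_k\Lambda^{-1}$. To the four lower coefficients we apply (16) and Markov's inequality at $\epsilon=\delta^3$. Each exceeds $\delta^2$ with probability at most $e^{-p}$, where
$$p=\delta^6R_n^2=\delta^7b\,n\log L\ge100\,n\log L .$$
This proves (iv). It is the step that requires $b$ to be large. ∎

For later use we record that
$$T_0\prec1,\qquad T_1,T_2\prec R^{-2},\qquad T_3\prec R^{-17/5},\qquad T_4\prec R^{-4}.$$
Since $\hat F_n^{(5)}=O(R^{-4})$, any field $U\prec1$ in the ball of radius $R/2$ satisfies
$$\hat F_n(U)=T_0+P(U)+O_\prec(R^{-17/5}),\qquad P(U)=T_1U+\tfrac12T_2[U,U]+\Theta_n*g_n(U).\tag{18}$$
In particular $\Delta_n\prec R^{-2}$.

## V. Flow of the marginal parameters

A field $\varphi_j$ at scale $j$ determines fields at finer scales through
$$\varphi_i=\Phi_i(\mathcal S\varphi_{i-1}),\qquad i>j.\tag{19}$$
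They satisfy $\|\varphi_i\|\le R_i/2$. By (12),
$$[\varphi_i]_0\le(2/L)[\varphi_{i-1}]_0+C[\hat F_i(0)]_0.\tag{20}$$
Hence $\varphi_i\prec1$, uniformly in $i$, when $\varphi_j=0$.

### A. Wavefunction and diffusion constant

For a stationary random linear operator $V$, let $Z[V]$ collect the moments of parabolic degree two of the kernel of $\mathbb EV$. The moment conditions on $\theta$ give $Z[\mathcal LV]=Z[V]$, and they identify $Z[F_n'(0)]$ with the coefficients of $Z_n$.

Start (19) from $\varphi_n=0$, and put $V=\hat F_i'(\varphi_i)$. Differentiating (7) gives, up to a negligible term,
$$F_{i-1}'(\varphi_{i-1})=\mathcal L\big[V+VHV+VHVHV(1-HV)^{-1}\big],$$
where $H$ acts by convolution. Write $V=A+B$, with $A=\Theta_i*(r_i+Z_i)$ deterministic and $B\prec R_i^{-2}$. For $A$ we use only the weak bound $CR_i^{-3/2}$, so that no constants accumulate in the induction.

The kernel $H$ annihilates polynomials of parabolic degree at most two, and translation invariant operators preserve that space. Hence
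$$Z[AHA]=Z[AHB]=Z[BHA]=0.$$
What remains gives
$$Z[F_{i-1}'(\varphi_{i-1})]-Z[F_i'(\varphi_i)]\prec R_i^{-4}.$$
At the cut-off, $F_M'(\varphi_M)$ is a multiplication operator, so its second moments vanish. Summing over $i>n$ gives $Z_n\prec R_n^{-2}$.

### B. A window of scales

To compute the change of a parameter from scale $k$ to $k-1$, we express both scales through a finer one, $k'\le M$. The ratio $\Lambda=L^{k'-k}$ will be a small power of $R$. Objects without an index belong to scale $k'$.

Let $j\in\{k-1,k\}$ and $|x|\le1$. Start (19) from the constant field with $\mathcal S^{k'-j}\varphi_j=sx$, and write $\varphi=\varphi_{k'}$. Iterating (7) gives
$$\varphi=sx+\mathcal H_j*\hat F(\varphi),\qquad F_j(\varphi_j)=\mathcal P^{k'-j}\hat F(\varphi),\tag{21}$$
where $\mathcal H_j$ is the kernel of $\sum_{j<i\le k'}\mathcal S^{k'-i}H\mathcal P^{k'-i}$. The errors in (21) are negligible, uniformly for complex $|s|\le R/(100\Lambda)$, so we may differentiate in $s$.

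The kernel $\mathcal H_j$ is supported in $B(0,C\Lambda)$ and satisfies
$$\int\mathcal H_j=0,\qquad \int_{B(z,1)}|\mathcal H_j|\le\frac{C}{(1+|z|)^{4}},\qquad \|\mathcal H_{k-1}-\mathcal H_k\|\le C\Lambda^{-4}.\tag{22}$$
Let $U_j$ be $\varphi$ at $s=0$. Then $U_j\prec1$, and (18) and Proposition 4(iii) give
$$U_j=\mathcal H_j*T_0+O_\prec(\Lambda^CR^{-2})=\mathcal H_j*\xi_{k'}+O_\prec(\Lambda^CR^{-\eta}).\tag{23}$$
Here and below the powers of $\Lambda$ are absolute constants.

### C. Noise amplitude

The form $\langle\!\langle\cdot,\cdot\rangle\!\rangle$ is positive semidefinite and invariant under $\mathcal P$. We have $w_{k-1}=\mathcal P(w_k+\Delta_k)$, and $\langle\!\langle\Delta_i,\Delta_i\rangle\!\rangle\prec R^{-4}$ by locality. The Cauchy–Schwarz inequality therefore gives
$$\mathcal A_{k-1}-\mathcal A_k=2\langle\!\langle\mathcal P^{k'-k}w_{k'},\Delta_k\rangle\!\rangle+O_\prec(R^{-4}).$$
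If the window would pass the cut-off, take $k'=M$; then $w_{k'}=0$.

Otherwise use $\mathcal P\Delta_k=F_{k-1}(0)-\mathcal PF_k(0)$. By (18), (21) and (23), the pairing equals
$$\big\langle\!\big\langle w,\ P(\mathcal H_{k-1}*T_0)-P(\mathcal H_k*T_0)\big\rangle\!\big\rangle+O_\prec(\Lambda^CR^{-17/5}).\tag{24}$$
The error may be integrated because both $\Delta_k$ and the displayed approximation depend locally on the noise, with range $C\Lambda\log^2R$ at scale $k'$.

The difference in (24) is a finite sum of terms $T[\mathcal K_1*T_0,\dots,\mathcal K_m*T_0]$, with $m\le3$ and $T\prec R^{-2}$. One of the kernels is $\mathcal H_{k-1}-\mathcal H_k$, and each of the others is $\mathcal H_k$ or $\mathcal H_{k-1}$.

Expand the expectation in joint cumulants of the factors $w$, $T$ and $\mathcal K_i*T_0$. This is legitimate because the expression is multilinear in them. A cumulant of $w$, $T$ and $T_0$ at various points is negligible unless all the points lie within $C\log^2R$ of one another.

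A block consisting of $w$ alone, or of one $\mathcal K_i*T_0$ alone, vanishes by oddness. A block $\{w,\mathcal K_i*T_0\}$ vanishes after integration over the position of $w$, because $\int\mathcal K_i=0$. Every other block contains $T$ or at least two kernels.

Let $\|\mathcal K\|_*$ be the $\ell^2$ norm of the integrals of $|\mathcal K|$ over unit cells. In a block containing $T$, all points are near the origin. In a block containing two kernels, we apply Cauchy–Schwarz to the sum over its position. In both cases the kernels contribute at most $\prod_i\|\mathcal K_i\|_*$, times a power of $\log R$. By (22),
$$\|\mathcal H_j\|_*\le C,\qquad\|\mathcal H_{k-1}-\mathcal H_k\|_*\le C\Lambda^{-1}.$$
We conclude that
$$\mathcal A_{k-1}-\mathcal A_k\prec\Lambda^{-1}R^{-2}+\Lambda^CR^{-17/5}.$$

Take $\Lambda\asymp R^{5\eta}$, with $\eta$ small enough that the first term dominates. The increment is then at most $R_k^{-2-4\eta}$ in absolute value. Since $\mathcal A_M=0$, summation gives $\mathcal A_n\le R_n^{-3\eta}$. This completes the proof of Proposition 4.

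### D. Cubic coupling

Now let $V_m=\hat F^{(m)}(U_j)$, and let primes on $\varphi$ denote $s$-derivatives at zero. By (21),
$$6g_j(x)=\mathbb E\big(V_3[\varphi',\varphi',\varphi']+3V_2[\varphi',\varphi'']+V_1\varphi'''\big),$$
up to a negligible term. From Section IV,
$$V_1\prec R^{-2},\qquad V_2=T_2+6\Theta*g[U_j,\cdot,\cdot]+O_\prec(R^{-17/5}),\qquad V_3=6\Theta*g+O_\prec(R^{-17/5}).$$

Differentiate the first equation in (21), starting from the Cauchy bounds $\|\varphi^{(m)}\|\le C\Lambda^mR^{1-m}$. Since $\mathcal H_j$ annihilates constants, we find
$$\varphi'-x\prec\Lambda^CR^{-2},\qquad \varphi''=\mathcal H_j*V_2[x,x]+O_\prec(\Lambda^CR^{-4}),\qquad \varphi'''\prec\Lambda^CR^{-17/5}.$$
For the same reason, $\varphi'-x$ has negligible mean. Therefore
$$6g_j(x)=\mathbb EV_3[x,x,x]+3\,\mathbb EV_2\big[x,\mathcal H_j*V_2[x,x]\big]+O_\prec(\Lambda^CR^{-27/5}).\tag{25}$$

We subtract (25) for $j=k$ from (25) for $j=k-1$. Put $\mathcal E=\Lambda^{-1}+\Lambda^CR^{-\eta}$. By (22) and (23), $U_{k-1}-U_k\prec\mathcal E$. Since $\hat F^{(4)}\prec R^{-4}$ on the segment joining these fields, the first term changes by $O_\prec(R^{-4}\mathcal E)$.

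In the second term we replace $V_2$ by $T_2+6\Theta*g[\mathcal H_j*\xi_{k'},\cdot,\cdot]$, with the same error. The three products containing $T_2$ pair a covariance of range $\log^2R$ with one of the kernels $\mathcal H_j$, $\mathcal H_j*\mathcal H_j$ or $\mathcal H_j*\mathcal H_j(-\cdot)$. By (22), these kernels change by $O(\Lambda^{-2})$ in $C^8$. So these products change by $O_\prec(R^{-4}\Lambda^{-2})$.

The remaining product is Gaussian. It equals $108\,I_j\sum_ig[s_i,x,g[s_i,x,x]]$, where
$$I_j=\int\frac{d^5\omega}{(2\pi)^5}\;\hat G|\hat G|^2\,m_j|m_j|^2\,\Xi,\qquad m_j(\omega)=1-\widehat{\Theta^{k'-j}}(L^{k'-j}\omega).$$
The factor $\Xi$ comes from $\Theta$ and the mollifier. It does not depend on $j$ and equals $1+O(|\omega|)$.

The difference $m_{k-1}-m_k$ decays rapidly for $|\omega|\gg\Lambda^{-1}$. In $I_{k-1}-I_k$ we may thus replace $\Xi$ by $1$ and $\Theta^{k'-j}$ by $\Theta^\infty$, with error $O(\Lambda^{-1})$. The function $\hat G|\hat G|^2$ is homogeneous of parabolic degree $-6$, so Frullani's formula gives
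$$I_{k-1}-I_k=\int_{1<|\vec p|<L}\frac{d^4p}{(2\pi)^4}\int\frac{d\omega_0}{2\pi}\,\frac{|\vec p|^2}{(\omega_0^2+|\vec p|^4)^2}+O(\Lambda^{-1})=\frac{\log L}{32\pi^2}+O(\Lambda^{-1}).$$

The table in Section IV gives $\beta_i\prec R^{-7/2}$, so $g=g_{k'}$ may be replaced by $g_k$. Take $\Lambda\asymp R^{\eta/(C+1)}$ and $\sigma$ small. Comparing with (2), we obtain
$$|\beta_k-(\log L)\,\mathcal B(g_k)|\le k^{-2-2\sigma}+k^{-17/10}\,\mathbf 1_{k>M-\log^2M}.\tag{26}$$
The last term covers the scales for which the window does not fit below the cut-off. The table also gives
$$|\mu_k|\le R_k^{-2+4\kappa}.\tag{27}$$
Both bounds hold whenever the scales $k,\dots,M$ are admissible. The one-loop formula thus governs the exact flow.

## VI. Renormalization of the RD system

### A. Counterterms

We now choose $(g_M,r_M)$ so that every scale is admissible. Put $\gamma_n=g_n/\lambda_n-Q$ and $A=b^{-1}\mathcal B'(Q)-1$. Define $\rho_n$ by
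$$\gamma_{n-1}=\Big(\frac n{n-1}\Big)^{A}\gamma_n+\rho_n .$$
If the scales $n,\dots,M$ are admissible, then (8), (26) and $\mathcal B(Q)=bQ$ give
$$|\rho_n|\le C\big(n^{-1-2\sigma}+n^{-7/10}\,\mathbf 1_{n>M-\log^2M}\big).\tag{28}$$
In this subsection $C$ may depend on $X$ and $Q$.

For arbitrary bare parameters, let $\tilde\rho_n$ and $\tilde\mu_n$ be the radial retractions of $\rho_n$ and $\mu_n$ to the balls (28) and (27). Choose $\sigma'\in(\sigma,2\sigma)$ that is not the real part of an eigenvalue of $A$. Let $\Pi_+$ and $\Pi_-$ project on the parts of the spectrum to the right and left of $\sigma'$. Set
$$\tilde\gamma_n=\sum_{n<k\le M}\Big(\frac{k-1}{n}\Big)^{A}\Pi_-\tilde\rho_k-\sum_{n_0<k\le n}\Big(\frac{k-1}{n}\Big)^{A}\Pi_+\tilde\rho_k,\qquad
\tilde r_n=-\sum_{n_0<k\le n}L^{-2(n-k)}\tilde\mu_k .$$
Both matrices in the first formula have norm at most $C(k/n)^{\sigma'}$. Hence $|\tilde\gamma_n|\le Cn^{-\sigma'}$ and $|\tilde r_n|\le CR_n^{-2+4\kappa}$. These imply (14) for $n_0$ large.

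The map $(\gamma_M,r_M)\mapsto(\tilde\gamma_M,\tilde r_M)$ is continuous and bounded, so it has a fixed point by Brouwer's theorem. For this choice the true and auxiliary trajectories start together. As long as they agree, the true one is admissible and the retractions are inactive, so they agree at the next scale too. Thus all scales are admissible.

### B. Large fields

We now use dissipativity to show that actual solutions lie in the domain of the effective reaction term.

**Lemma 5.** *Let $g$ be $\lambda$-dissipative, and let $D\phi=g(\phi)+r\phi+h$ on $B(z,\ell)$. Then*
$$|\phi(z)|\le C\Big(\frac{\ell^{-2}+|r|}{\lambda}\Big)^{1/2}+C\Big(\frac{\sup|h|}{\lambda}\Big)^{1/3}.$$

*Proof.* Take a cut-off $0\le\psi\le1$ supported in the ball, with $\psi(z)=1$ and $|D\psi|+|\nabla\psi|^2\le C\ell^{-2}$. Let $S>0$ be the maximum of $\psi|\phi|$. At a maximum point, choose $e$ as in the definition of dissipativity. The scalar $\psi\,e(\phi)$ is also maximal there, so
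$$0\le D(\psi\,e(\phi))=\psi\,e(D\phi)+\big(D\psi+2|\nabla\psi|^2/\psi\big)|\phi| .$$
Multiplying by $\psi^2$ gives $\lambda S^3\le(C\ell^{-2}+|r|)S+\sup|h|$. ∎

Call scale $n$ *good* if $\omega_n\le C\delta^2$ on $B(0,L^n)$, with the constant of Proposition 4(iv). For $n=M$ we also require the derivatives of $\xi_M$ up to order 20 to be at most $\delta^2R_M$ there. Let $n_*\in[n_0,M+1]$ be the least integer such that all scales from $n_*$ to $M$ are good. Gaussian tails, Proposition 4(iv) and a union bound over cells give
$$\mathbb P(n_*>n)\le CL^{-94n}.\tag{29}$$

We claim that for $n_*\le n\le M$ there is a field $\tilde\phi_n$ with $\|\tilde\phi_n\|\le R_n/2$ such that
$$\tilde\phi_n=\phi_n,\qquad |f_n-\hat F_n(\tilde\phi_n)|_z\le e^{-n^{3/2}}\tag{30}$$
on a ball containing $B(0,L^n/2)$. The proof is by downward induction. Each step shrinks the ball by $O(n^2)$ in the units of scale $n$. This is affordable because $\sum_{n\ge n_0}n^2L^{-n}$ is small.

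At $n=M$ the map $g_M$ is $(c\lambda_M/2)$-dissipative. Lemma 5, with $\ell=M^2$, gives $|\phi_M|\le C(\delta/c)^{1/3}R_M$. Interior estimates for the heat operator, applied to each $e(\phi_M)$, give the same bound in $C^8$. We obtain $\tilde\phi_M$ by multiplying by a cut-off, and the error in (30) is zero.

Assume the claim at a scale $n>n_*$, and put $\psi=\phi_n/R_n$. By (14), (30) and goodness,
$$D\psi=\delta\,\Theta_n*Q(\psi)+O(\delta^2).$$
In particular $|\psi|\le1$ and $|D\psi|\le C\delta$. The interior estimate on balls of radius $\delta^{-1/2}$ shows that $\psi$ oscillates by at most $C\sqrt\delta$ on unit balls. Hence
$$D\psi=\delta\,Q(\psi)+O(\delta^{3/2}).$$
Lemma 5, with $\ell=n^2$, now gives $|\psi|\le C(\sqrt\delta/c)^{1/3}$ on a smaller ball.

Since $\phi_{n-1}=L(\theta*\phi_n)(L\,\cdot)$, its $C^8$ norm there is at most $C(\sqrt\delta/c)^{1/3}R_{n-1}$. For small $\delta$, a cut-off produces the required $\tilde\phi_{n-1}$.

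It remains to check the error in (30). Let $\varepsilon_n$ denote its size at scale $n$. By (5), the field
$$\tilde\phi_n-\mathcal S\tilde\phi_{n-1}-H*\hat F_n(\tilde\phi_n)$$
is $O(\varepsilon_n)$ inside the ball and $O(R_n)$ outside. At points $z$ a distance $n^2$ inside, (12) therefore gives
$$[\tilde\phi_n-\Phi_n(\mathcal S\tilde\phi_{n-1})]_z\le C(\varepsilon_n+R_ne^{-n^2/2}).$$
There $F_n=\hat F_n$, so (5) and (7) give $\varepsilon_{n-1}\le C(\varepsilon_n+R_ne^{-n^2/2})$. This proves the claim.

Thus $|\phi_n|\le R_n$ for $n\ge n_*$. For $n<n_*\le M$, block averaging gives $|\phi_n|\le CL^{n_*-n}R_{n_*}$. If $n_*=M+1$, Lemma 5 bounds $\phi_M$ by a function of the noise whose moments are polynomial in $M$. With (29) and Hölder's inequality, these bounds prove Theorem 1(a).

### C. The continuum limit

Fix $M$ and solve (3) with zero data on increasing cylinders. The maximum principle excludes blow-up. Average the joint law of solution and noise over increasing sets of translations. Lemma 5 and interior regularity give local compactness, and any limit is a stationary solution. It is non-anticipating, because the independence from the future noise survives averaging and weak limits.

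Since $\phi_n-\mathcal S\phi_{n-1}=D(H*\phi_n)$, we have
$$\phi=L^{n_0}\phi_{n_0}(L^{n_0}\cdot)+D\sum_{n_0<n\le M}L^{-n}(H*\phi_n)(L^n\cdot).$$
By (a), the first term and the sum are locally bounded functions, with 50 moments uniformly in $M$. This proves (b). It also shows that lower moments of the block fields pass to the limit. It therefore suffices to prove (c) and (d) uniformly in $M\ge2n$.

Work on the event $n_*\le n/2$. Its complement contributes negligibly, by (a) and (29). By (5) and (30), the fields $\tilde\phi_i$ obey (20) up to negligible errors. Starting at scale $n/2$, we get $\tilde\phi_i\prec1$ for $i\ge3n/4$. Then (18) gives
$$f_i-\xi_i=w_i+O_\prec(R^{-2})\prec R^{-\eta}.$$
Next iterate
$$\phi_i-\Psi_i=\mathcal S(\phi_{i-1}-\Psi_{i-1})+H*(f_i-\xi_i).$$
Since $\mathcal S$ contracts by $L^{-1}$, we obtain
$$\phi_i-\Psi_i\prec R^{-\eta}\qquad(n\le i\le2n).\tag{31}$$
These bounds hold near every point of $B(0,L^i/8)$, and they prove (c).

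### D. The four-point function

Take $y=(-t_0,\vec0)$ with $t_0\ge4$. Let $\mathring Y=Y_n-\mathbb EY_n$, and put
$$\mathsf h=\mathring Y^3-3(\mathbb E\mathring Y^2)\mathring Y-\mathbb E\mathring Y^3 .$$
The left side of (6) is $\mathbb E[f_n(0)\mathsf h]$. Let $\mathsf h_0$ be the Wick cube of $Y^0=e(\Psi_n(y))$. By (31), $\mathsf h-\mathsf h_0$ has $L^2$ norm $O(R^{-\eta/2})$.

Choose $k$ with $\Lambda=L^{k-n}\asymp\log^2R$. Then
$$f_n(0)=\Lambda^3\int\Theta^{k-n}(-z)f_k(\Lambda z)\,dz .$$
By (18), (30) and (31) at scale $k$,
$$f_k=T_0+P(\Psi_k)+O(R^{-2-\eta/2})\quad\text{in }L^2 .$$

Split the noise into an earlier and a later part, at time $-1$ in the units of scale $n$. Up to negligible errors, $T_0$, $T_1$ and $T_2$ at the points $\Lambda z$ depend only on the later part. That part is independent of the centred variable $\mathsf h$, so $T_0$ does not contribute.

In the remaining term we replace $\mathsf h$ by $\mathsf h_0$. Given the later noise, the terms with $T_1$ and $T_2$ are polynomials of degree at most two in the earlier noise. They are therefore orthogonal to $\mathsf h_0$. For the cubic term, Wick's theorem gives
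$$\mathbb E[g_k(\Psi_k)\,\mathsf h_0]=6\,g_k\big(\mathbb E[\Psi_kY^0]\big).$$

The free covariance is $\Sigma\,\Gamma$, where $\Gamma(t,\vec x)=\frac12\int_{|t|}^\infty G(s,\vec x)\,ds$. Hence
$$\mathbb E[\Psi_k(\Lambda z)Y^0]=\Lambda^{-1}\big((\Theta^\infty*\Gamma)(y-z)+o(1)\big)\Sigma e .$$
All errors are $o(R^{-2})$ after multiplication by $\Lambda^3$, and $g_k=\lambda_n(Q+o(1))$. This proves (6), with
$$I_0=\int\Theta^\infty(-z)\,\big[(\Theta^\infty*\Gamma)(y-z)\big]^3dz .$$
As $t_0\to\infty$ we have $I_0\sim(32\pi^2t_0)^{-3}$, so $I_0>0$ for a fixed large $t_0$. The proof of Theorem 1 is complete. ∎

## VII. Discussion

We have shown that stochastic RD equations can have non-trivial steady states in four dimensions with the cut-off removed. The pattern found at one loop in lower dimensions [1] holds here without any loop approximation: only the reaction term needs counterterms. By Theorem 1(c), the field at short distances is the free field with the bare diffusion constant and noise amplitude. By Theorem 1(d), the interaction survives and decays logarithmically, with the coefficient fixed by the beta function.

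Two properties of the reaction term work together. Asymptotic freedom with large $b$ makes the noise perturbative, almost surely, at every sufficiently small scale in a bounded region. Dissipativity then brings any solution into the perturbative domain, one scale at a time.

The two properties are incompatible for an equilibrium gradient system. If $\Sigma$ is the identity and $Q=\nabla\mathcal U$, then $\mathcal B(Q)=\nabla|\mathcal U''|^2/(64\pi^2)$. So $b>0$ forces $\mathcal U\ge0$, which is the unstable sign.

The result has two limitations. First, we obtain limits in law along subsequences. We do not prove that the limit is unique or that it is a function of the noise; for the unstable equation, local convergence in probability is proved in [10]. Second, the number of components is finite but large, and we have not estimated it. Whether a system with few species has such a limit remains open.

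## Appendix A: A dissipative asymptotically free reaction term

Let $X$ consist of pairs $(u,v)$ of real $N_1\times N_2$ matrices. Its norm is the operator norm of the stacked matrix $\psi=\binom uv$. The noise entries are independent, with variance $3/4$ for $u$ and $1$ for $v$. Condition (1) holds because the dual norm dominates the Frobenius norm, which we denote by $|\cdot|_F$.

We look for $Q=(\partial_u\mathcal U,-\partial_v\mathcal U)$ with $\mathcal U$ quartic. Formula (2) can be written $32\pi^2\mathcal B(Q)=\sum_iQ''[s_i,Q's_i]$. It shows that $32\pi^2\mathcal B(Q)$ has the same form as $Q$, with potential $\frac12\sum_{\alpha\beta}\Sigma_{\alpha\alpha}J_\beta\,\mathcal U_{\alpha\beta}^2$. Here $J_\beta=1$ on $u$ and $J_\beta=-1$ on $v$. Thus $\mathcal B(Q)=N_2Q/(128\pi^2)$ provided that
$$\mathcal U=\frac1{2N_2}\Big(3|\mathcal U_{uu}|_F^2+|\mathcal U_{uv}|_F^2-4|\mathcal U_{vv}|_F^2\Big).\tag{A1}$$

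Introduce the invariants
$$S_0=|uv^T|_F^2,\quad S_1=|uu^T|_F^2,\quad S_2=|vv^T|_F^2,\quad A=|u|_F^2,\quad B=|v|_F^2,$$
and set
$$\mathcal U=\frac{y_0}2S_0+\frac{y_1}4S_1+\frac{y_2}4S_2+\frac1{N_1}\Big(\frac{h_0}2AB+\frac{h_1}4A^2+\frac{h_2}4B^2\Big).$$
With $s=(h_0B+h_1A)/N_1$ and $k_i=2h_i/N_1$, the second derivatives are
$$
\begin{aligned}
\mathcal U_{u_{ai}u_{bj}}&=\delta_{ab}(y_0v^Tv+y_1u^Tu)_{ij}+(y_1uu^T+s)_{ab}\delta_{ij}+y_1u_{aj}u_{bi}+k_1u_{ai}u_{bj},\\
\mathcal U_{u_{ai}v_{bj}}&=y_0(uv^T)_{ab}\delta_{ij}+y_0u_{aj}v_{bi}+k_0u_{ai}v_{bj}.
\end{aligned}
$$
Squaring and summing gives
$$
\begin{aligned}
|\mathcal U_{uv}|_F^2={}&(N_2+2)y_0^2S_0+(y_0^2+k_0^2)AB+4y_0k_0S_0,\\
|\mathcal U_{uu}|_F^2={}&N_2(y_1^2S_1+2y_1sA+N_1s^2)+N_1(y_0^2S_2+2y_0y_1S_0+y_1^2S_1)\\
&+2(y_1A+N_1s)(y_0B+y_1A)+(y_1^2+k_1^2)A^2\\
&+2(y_1+k_1)(y_0S_0+2y_1S_1+sA)+2y_1k_1S_1 .
\end{aligned}
$$
The formula for $\mathcal U_{vv}$ follows by exchanging the two species.

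Equation (A1) is thus a system of six equations, polynomial in the six couplings, in $\tau=N_1/N_2$ and in $1/N_1$. At $\tau=0$ its right side is $\frac12y_0^2S_0$ plus terms quadratic in $(y_1,y_2,h_0,h_1,h_2)$. So $y_0=1$, with all other couplings zero, is a solution with invertible Jacobian.

At these values of the couplings, the right side for general $\tau$ is
$$\tfrac12S_0+\tfrac\tau2\big(3S_2-4S_1+AB/N_1+2S_0/N_1\big).$$
The implicit function theorem gives a solution for small $\tau$, uniformly in $1/N_1\in[0,1]$. It has $y_0=1+O(\tau)$ and
$$(y_1,y_2,h_0,h_1,h_2)=(-8\tau,\,6\tau,\,\tau,\,0,\,0)+O(\tau^2).$$
The reaction term is
$$
\begin{aligned}
Q_u&=y_0uv^Tv+y_1uu^Tu+N_1^{-1}(h_0B+h_1A)\,u,\\
Q_v&=-y_0vu^Tu-y_2vv^Tv-N_1^{-1}(h_0A+h_2B)\,v .
\end{aligned}
$$

To check dissipativity, let $|\psi|=1$. Choose a unit vector $\mathbf a$ with $(u^Tu+v^Tv)\mathbf a=\mathbf a$, and put $e(\psi')=(\psi\mathbf a)\cdot(\psi'\mathbf a)$. Then $|e|=e(\psi)=1$.

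The $y_0$ terms cancel in $e(Q)$, because $u^Tu\,v^Tv-v^Tv\,u^Tu$ is antisymmetric. Also $A,B\le N_1$. Therefore
$$e(Q)\le y_1|u^Tu\,\mathbf a|^2-y_2|v^Tv\,\mathbf a|^2+|h_0|+|h_1|+|h_2| .$$
The two vectors sum to $\mathbf a$, so their squared lengths sum to at least $1/2$. Hence $e(Q)\le-2\tau+O(\tau^2)\le-\tau$ for small $\tau$.

The trilinear norm of $Q$ is at most an absolute constant $C_0$. So $Q/C_0$ has norm at most one, is $(\tau/C_0)$-dissipative, and has $b=N_2/(128\pi^2C_0)$. Fix $1/\tau$ to be a large integer and let $N_1$ grow. This proves Theorem 2. ∎

The whole construction respects the group $O(N_1)\times O(N_1)\times O(N_2)$, and the fixed point in Section VI A may be taken among equivariant maps. The counterterms for this system then consist of eight cubic couplings and two decay rates.

## Appendix B: An averaging inequality

**Lemma 6.** *Let $Y$ be a centred stationary field with values in the $m$-linear maps of $X$, where $0\le m\le3$. Suppose that $|Y|\le C$, and that $Y(z)$ changes by at most $Ce^{-\ell/C}$ when the noise is altered outside $B(z,\ell)$. Suppose also that for some $0<a<2$,*
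$$\|Y(0)\|_{L^s}\le C(\sqrt s/R)^a\qquad(s\ge1).$$
*Let $\psi$ be a scalar function supported in $B(0,2)$ with $|\psi|\le1$. Then for $1\le p\le R^2$, $q=p+N$ and $\Lambda\ge1$,*
$$\Big\|\int\psi(z)Y(\Lambda z)\,dz\Big\|_{L^p}\le C\log^6\!\big(2\Lambda R/\sqrt p\big)\,R^{-a}\,h(q/\Lambda^6).$$
*Here $h(s)=s^{1/2}$ for $s\le1$ and $h(s)=s^{a/2}$ for $s\ge1$. The constant is independent of $X$.*

In Section IV we use two consequences of the form of $h$. One is $h(q/\Lambda^6)\le q^{a/2}\Lambda^{-3\min(a,1)}$, and the other is $h(s)\le s^{1/2}+s^{a/2}$.

*Proof.* Take $1/8$-nets of the unit spheres of $X$ and $X^*$. The norm of a tensor is at most twice the largest of its values on these nets, and there are at most $C^N$ such values. Since $C^{N/q}\le C$, it suffices to bound one real scalar component in $L^q$.

Let $\ell=C\log(2\Lambda R/\sqrt p)$. Replace $Y(z)$ by its conditional expectation given the noise in $B(z,\ell)$. The moment bounds are preserved. The error is at most $C(\sqrt p/\Lambda R)^6$, which is below the claimed bound.

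Divide space-time into parabolic boxes of side $C\ell$, and sort them into a bounded number of classes of mutually independent boxes. Each class contributes $CR^{-a}$ times an average $\bar Y$ of $\nu\asymp\max(1,(\Lambda/\ell)^6)$ independent centred variables $Y_i$, with $\|Y_i\|_{L^s}\le s^{a/2}$.

Expanding the exponential gives
$$\log\mathbb Ee^{tY_i}\le Ct^2\quad(|t|\le1),\qquad \log\mathbb Ee^{tY_i}\le C|t|^{2/(2-a)}\quad(|t|\ge1).$$
For $t=q/h(q/\nu)$ it follows that $\mathbb Ee^{\pm t\bar Y}\le e^{Cq}$. Since $|\bar Y|^q\le(q/t)^qe^{t|\bar Y|}$, we obtain $\|\bar Y\|_{L^q}\le Ch(q/\nu)$. Finally, $h(q/\nu)\le C\ell^6h(q/\Lambda^6)$. ∎

## References

[1] D. Hochberg, C. Molina-París and M. Visser, *Heat kernel regularization of the effective action for stochastic reaction–diffusion equations*, Phys. Rev. E **63**, 036132 (2001).

[2] G. Da Prato and A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. **31**, 1900 (2003).

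[3] M. Hairer, *A theory of regularity structures*, Invent. Math. **198**, 269 (2014).

[4] A. Kupiainen, *Renormalization group and stochastic PDE's*, arXiv:1410.3094.

[5] J.-C. Mourrat and H. Weber, *The dynamic $\Phi^4_3$ model comes down from infinity*, arXiv:1601.01234.

[6] A. Moinat and H. Weber, *Space-time localisation for the dynamic $\Phi^4_3$ model*, arXiv:1811.05764.

[7] A. Chandra, A. Moinat and H. Weber, *A priori bounds for the $\Phi^4$ equation in the full sub-critical regime*, arXiv:1910.13854.

[8] S. Coleman and D. J. Gross, *Price of asymptotic freedom*, Phys. Rev. Lett. **31**, 851 (1973).

[9] M. Aizenman and H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. Math. **194**, 163 (2021).

[10] L. Ferdinand, *Local well-posedness of the multicomponent dynamical $\Phi^4_4$*, arXiv:2612.22239.

[11] J. T. Young, A. V. Gorshkov, M. Foss-Feig and M. F. Maghrebi, *Non-equilibrium fixed points of coupled Ising models*, arXiv:1903.02569.

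[12] J. Berges, R. Gurau and T. Preis, *Asymptotic freedom in a strongly interacting scalar quantum field theory in four Euclidean dimensions*, arXiv:2301.09514.

[13] P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.

[14] P. Duch, M. Gubinelli and P. Rinaldi, *Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime*, arXiv:2303.18112.

[15] I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. **22**, 1679 (1994).
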